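\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\lsm}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
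\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Solitons with large long-range radiation]{Multi-solitons with large
prescribed radiation for the critical long-range nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40, 35C08}
\keywords{Nonlinear Schr\"odinger equation, long-range scattering, multi-soliton,
large final state, threshold resonance}

\begin{abstract}
We solve the final-state problem with solitons for the focusing nonlinear
Schr\"odinger equation on $\R^3$ with the critical long-range power. Given finitely
many ground state solitons with distinct velocities and any final datum with
$\jb x^2u_+\in L^2$, we construct a global solution which converges to the sum of
these solitons and the modified free wave of $u_+$. The radiation may be large, it
need not vanish along the soliton trajectories, and no spectral hypothesis is made.

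The main ingredient is an $L^2$ estimate on long time intervals in which the solitons
cause no growth. It combines an invariant inner product for the flow linearized at a
soliton, Strichartz estimates with a loss that allow for any threshold behavior, and
the Hamiltonian structure of the discrete modes. We also prove, without numerical
computation, that the threshold is regular in the radial sector. This determines how a
soliton scatters the radiation.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu+\tfrac12\Delta u+|u|^{2/3}u=0,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
The power is $2/d$ with $d=3$, the borderline between short and long range. Every
datum in $L^2$ has a unique global solution in the Strichartz class \cite{Ts}, which we
call an $L^2$ solution.

The equation has two elementary kinds of large-time behavior. The first is radiation.
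For a final datum $u_+$ with unitary Fourier transform $W:=\widehat{u_+}$, the modified
free wave is
\begin{equation}\label{profile}
A_W(t,x):=(it)^{-3/2}e^{i|x|^2/(2t)}V(t,x/t),\qquad V(t):=We^{i|W|^{2/3}\log t}.
\end{equation}
The second is a soliton. Let $Q_\omega$ be the positive radial $H^1$ solution of
$-\frac12\Delta Q_\omega+\omega Q_\omega=Q_\omega^{5/3}$, which is unique \cite{Kw}.
For $\omega_j>0$, $v_j,x_j\in\R^3$ and $\gamma_j\in\R$, equation \eqref{nls} has the
solution
\begin{equation}\label{soliton}
S_j(t,x):=e^{i\gamma_j+i(\omega_j+|v_j|^2/2)t+iv_j\cdot(x-x_j-v_jt)}
Q_{\omega_j}(x-x_j-v_jt).
\end{equation}
Soliton resolution predicts that a generic localized solution approaches a sum
$\sum_jS_j+A_W$. The final-state problem asks the converse: which of these sums occur?

For radiation alone, small final data were treated by Ozawa \cite{Oz} for $d=1$ and by
Ginibre and Ozawa \cite{GO} for $d=2,3$; see also Hayashi and Naumkin \cite{HN}.
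Kawamoto and Mizutani \cite{KM} removed the smallness for the defocusing equation on the
line. Very recently, Shen and Wu \cite{SW} removed it for both signs and $d\le3$, for
all $u_+$ with $\jb x^su_+\in L^2$, $d/2<s\le2$.

For solitons alone, the construction is due to Merle \cite{Me} at the mass-critical
power and to Martel and Merle \cite{MM} at subcritical powers, including \eqref{nls}.
Solitons with distinct velocities interact exponentially weakly, and these proofs rely
on that fact.

Less is known when both are present. The integrable cubic equation on the line is
described by inverse scattering \cite{BJM}. For non-integrable NLS, solitons with small
radiation arise in the asymptotic stability theory of Perelman \cite{Pe} and Rodnianski,
Schlag and Soffer \cite{RSS} and, with long-range radiation in one dimension, of Collot
and Germain \cite{CG}. These works assume spectral properties of the linearized
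operator. The closest final-state result known to us is that of C\^ote \cite{Co}, who
prescribed solitons and a large linear wave for the quartic KdV equation. That problem is
short range, and its solitons and radiation travel in opposite directions. For
\eqref{nls}, Murphy and Nakanishi \cite{MN} proved that no solution converges to a sum
of solitons and a nonzero \emph{unmodified} free wave.

We show that, with the logarithmic correction, every such sum with distinct velocities
and localized $u_+$ occurs. At time $t>0$ put
\[
D:=\nabla-ix/t,\qquad \|f\|_\Sigma:=\|f\|_2+\|Df\|_2 .
\]
This norm controls $L^2\cap L^6$, and it controls $H^1$ on each region $|x|\le Ct$.

\begin{thm}[Solitons with large prescribed radiation]\label{main}
Let $N\ge1$, and let $S_1,\dots,S_N$ be solitons \eqref{soliton} with pairwise distinct
velocities $v_j$. Let $\jb x^2u_+\in L^2(\R^3)$. Then \eqref{nls} has a global $L^2$
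solution $u$ such that, for all large $t$,
\begin{equation}\label{rate1}
\Big\|u(t)-\sum_{j=1}^NS_j(t)-A_W(t)\Big\|_\Sigma\lsm t^{-1/5}.
\end{equation}
More precisely, there are $\wt\gamma_j(t)\in\R$ and $\wt x_j(t)\in\R^3$, both
$O(t^{-1/5})$, such that
\begin{equation}\label{rate2}
\Big\|u(t)-\sum_{j=1}^Ne^{i\wt\gamma_j(t)}S_j(t,\cdot-\wt x_j(t))-A_W(t)\Big\|_\Sigma
\lsm t^{-1}(\log t)^2 .
\end{equation}
\end{thm}

\begin{remark}[Size and overlap]
There is no restriction on the size of $u_+$, on the frequencies $\omega_j$, or on the
nonzero relative speeds. The values $W(v_j)$ are arbitrary, so each soliton may travel
inside the bulk of the radiation for all time. The rate in \eqref{rate2} is the one
obtained in \cite{SW} for $s=2$ without solitons.
\end{remark}

\begin{remark}[The spectrum of the soliton]
The linearization at $Q_\omega$ is expected to have internal modes \cite{CGNT}. Kim
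\cite{Ki} has excluded embedded eigenvalues away from the thresholds, but we do not need
this. Our argument allows internal modes, embedded eigenvalues and threshold
eigenvalues, and it uses no Fermi golden rule. Apart from Weinstein's coercivity
\cite{We}, it needs one spectral fact, which is proved in Proposition~\ref{threshold}.
For related threshold questions about scalar operators, see \cite{CHS,GT}.
\end{remark}

\begin{remark}[What is not proved]
Theorem~\ref{main} is an existence statement, and we do not prove that $u$ is unique. We
also do not treat weights $s<2$ or the dimension $d=2$. In two dimensions the wave
scattered by a soliton decays too slowly for the present argument.
\end{remark}

\subsection{The main difficulty}

Near $S_j$ the radiation has size $t^{-3/2}$. In the frame of the soliton it oscillates
exactly at the threshold of the continuous spectrum. The soliton therefore scatters it,
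and even for a regular threshold the scattered wave has $L^2$ norm of order $t^{-5/4}$.
The low regularity of $W$ and of the nonlinearity obstructs an expansion to high order.
We must work with a correction $h$ which decays only slightly faster than $t^{-1}$.

This defeats the two standard methods. The localized energy of \cite{MM,MMT} obeys an
inequality $|E'|\le Ct^{-1}E+\cdots$. The constant $C$ is large when $W$ is large or the
relative speeds are small, and backward integration then requires fast decay. A
perturbative argument, on the other hand, must bound the nonlinear term $|h|^{5/3}$ by
$o(t^{-1})|h|$. On modes which do not disperse, this requires $h=o(t^{-3/2})$.

\subsection{Our approach}

As in \cite{Me,MM}, we solve backward from a large time and pass to the limit. The key
step is to prove, under the bootstrap hypothesis $\|h\|_\Sigma\le t^{-6/5}$, that
\begin{equation}\label{intro-block}
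\|h(T)\|_2\le C_*L\|h(LT)\|_2+o(T^{-6/5})\qquad(T\to\infty),
\end{equation}
with $C_*$ independent of $L$. Since $6/5>1$, this can be iterated for one large $L$.
The use of such intervals is taken from \cite{SW}.

\subsubsection{The scattered wave}
We correct the radiation near each soliton by a radial solution of the threshold system,
as one does with the zero-energy solution in potential scattering. The same correction,
applied to test functions, shows that the solitons do not affect the low frequencies
of $h$.

\subsubsection{Near the solitons}
On the continuous spectrum we replace the energy by the quasi-particle number, familiar
from Bogoliubov theory. It is conserved by the linearized flow and differs from
$\|h\|_2^2$ by a compact form. The numbers of different solitons can therefore be glued
without the loss $C/t$. The discrete modes are controlled by their nonlinear
Hamiltonian.

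\subsubsection{Away from the solitons}
What remains is the exchange of mass between $h$ and the radiation. At low frequencies
we use the linear estimate of Shen and Wu. At high frequencies we use a variant of their
modified energy, after removing a ball of radius about $\delta\sqrt T$ around each
soliton. Once \eqref{intro-block} is known, a pseudo-conformal energy recovers $Dh$.

\section{Preliminaries}

\subsection{Notation}

Implicit constants may depend on $W$ and on the solitons. We regard $L^2(\R^3;\C)$ as a
real Hilbert space with $\jb{f,g}:=\Re\int f\bar g$. We fix a radial
$\chi\in C_c^\infty(\{|x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ for $|x|\le1$.

Let $F(z):=|z|^{2/3}z$. Its real differential and the Taylor remainder are
\[
F'(z)h=\tfrac43|z|^{2/3}h+\tfrac13|z|^{-4/3}z^2\bar h,\qquad
\cN_z(h):=F(z+h)-F(z)-F'(z)h .
\]
The map $F'(z)$ is symmetric, and $|F'(z)-F'(z')|\lsm|z-z'|^{2/3}$. We have
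\begin{gather}
|\cN_z(h)|\lsm\min\{|h|^{5/3},|z|^{-1/3}|h|^2\},\label{N1}\\
|\cN_z(h)-\cN_z(k)|\lsm(|h|+|k|)^{2/3}|h-k|,\qquad
|\cN_z(h)-\cN_{z'}(h)|\lsm|z-z'|^{2/3}|h|.\label{N2}
\end{gather}
The unitary map $\cP_tf(x):=(it)^{-3/2}e^{i|x|^2/(2t)}f(x/t)$ satisfies
\[
\big(i\partial_t+\tfrac12\Delta\big)\cP_t=\cP_t\big(i\partial_t+\tfrac1{2t^2}\Delta\big),
\qquad F(\cP_tf)=t^{-1}\cP_tF(f),\qquad D\cP_t=t^{-1}\cP_t\nabla .
\]
Thus $A_W=\cP_tV$, and $\cP_tb$ solves \eqref{nls} exactly when $b$ solves the ray
equation
\begin{equation}\label{ray}
i\partial_tb+\tfrac1{2t^2}\Delta b+\tfrac1tF(b)=0 .
\end{equation}
Since $D$ is conjugate to $\nabla$ by a phase, the chain rule for $F$ and the Sobolev
inequalities hold with $D$ in place of $\nabla$. We write $D^2$ for the matrix
$(D_kD_l)$.

\subsection{Useful lemmas}

The first lemma is \cite[Corollary 3.7]{SW}, written in the ray variables. It is proved
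there for all bounded H\"older continuous $W$, and $H^2(\R^3)\subset C^{0,1/2}$.

\begin{lem}[Shen--Wu]\label{SWlem}
Let $W\in H^2$ and $\sigma>0$. There are $C_\sigma,T_\sigma$ with the following property.
If $t_1\ge t\ge T_\sigma$, and $z\in C([t,t_1];L^2)$ solves
\begin{equation}\label{linray}
i\partial_tz+\tfrac1{2t^2}\Delta z+\tfrac1tF'(V)z=f
\end{equation}
with $f\in L^1L^2$, then
\[
\|z(t)\|_2\le C_\sigma(t_1/t)^\sigma\|z(t_1)\|_2
+C_\sigma\int_t^{t_1}(\tau/t)^\sigma\|f(\tau)\|_2\,d\tau .
\]
\end{lem}

We also use $\|V(t)\|_{H^2}\lsm(\log t)^2$ for $t\ge2$, from \cite[Lemma 2.2]{SW}. The
next proof is that of \cite[Lemma 2.1]{SW} with a different exponent.

\begin{lem}[Composition estimate]\label{comp}
If $f\in H^2$, then $F(f)\in H^2$ and
\[
\|\nabla^2F(f)-F'(f)\nabla^2f\|_2\lsm\|f\|_\infty^{1/2}\|\Delta f\|_2^{5/6}\|\nabla f\|_4^{1/3},
\qquad \|F(f)\|_{H^2}\lsm\|f\|_\infty^{2/3}\|f\|_{H^2}.
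\]
\end{lem}

\begin{proof}
Let $f_\delta:=(|f|^2+\delta^2)^{1/2}$ and $I:=\int f_\delta^{-4/5}|\nabla f|^4$. The
divergence of $f_\delta^{-4/5}|\nabla f|^2\Re(\bar f\nabla f)$ has integral zero, so
\[
\tfrac15I\lsm\int f_\delta^{1/5}|\nabla f|^2|\nabla^2f|
\lsm I^{1/2}\|f_\delta\|_\infty^{3/5}\|\Delta f\|_2 .
\]
By H\"older's inequality,
$\|f_\delta^{-1/3}|\nabla f|^2\|_2\le I^{5/12}\|\nabla f\|_4^{1/3}$. The terms of
$\nabla^2(f_\delta^{2/3}f)$ which do not contain $\nabla^2f$ are
$O(f_\delta^{-1/3}|\nabla f|^2)$. Letting $\delta\to0$ gives the first estimate. The
second follows from $\|\nabla f\|_4^2\lsm\|f\|_\infty\|\Delta f\|_2$.
\end{proof}

\subsection{A threshold system}

The notation of this subsection is local to it. Write
$Q_\omega(x)=\omega^{3/2}Q(\sqrt{2\omega}\,x)$, so that $-\Delta Q+Q=Q^{5/3}$. With
$r=|x|$, set
\[
U:=Q^{2/3},\qquad U_0:=U(0),\qquad \kappa:=\tfrac34U_0,\qquad y:=-Q'/Q .
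\]
It is classical that $y>0$ for $r>0$ and that $y\to1$ as $r\to\infty$.

\begin{lem}[Bounds for the ground state]\label{ground}
We have $\frac85<U_0<\frac{14}5$, and
\begin{equation}\label{Ubounds}
y^2\le\tfrac34(U_0-U),\qquad U\le U_0\big(1+(1+\kappa)\sinh^2(r/6)\big)^{-2}.
\end{equation}
\end{lem}

\begin{proof}
Put $g:=y/r$. The equation for $Q$ reads $y'=y^2-2g+U-1$, and $U'=-\frac23yU$. In
particular $3g(0)=U_0-1$. The functions $M_1:=r^4Q^2g'$ and
$M_2:=r^4Q^{7/3}(gQ^{-1/3})'=M_1+\frac13r^5Q^2g^2$ vanish at $0$ and at $\infty$.
Differentiation gives
\[
M_1'=\tfrac23r^4Q^2g\,(3g-U),\qquad M_2'=\tfrac13r^4Q^2g\,(5g-2).
\]
Since $3g-U=-1$ at the origin, $M_1<0$ for small $r>0$. At a first positive zero of
$M_1$ we would have $3g-U\ge0$ and $(3g-U)'=-U'>0$. From there on, $M_1$ and $3g-U$
would both be positive and increasing, contrary to $M_1(\infty)=0$. Hence $g$ is
decreasing. Then $M_2'$ changes sign only from positive to negative, so $M_2\ge0$ and
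$gQ^{-1/3}$ is nondecreasing.

Let $f:=(U_0/U)^{1/2}$. Then $f'/r=fg/3$ is nondecreasing, so $f-1\le rf'/2$. For
$I_n:=\int_0^\infty f^{-n}r^2\,dr$ this gives
\[
I_n-I_{n+1}\le\frac12\int_0^\infty r^3f'f^{-n-1}\,dr=\frac3{2n}I_n .
\]
The Pohozaev identities give $\int UQ^2=\frac85\int Q^2$, that is,
$U_0=\frac85I_6/I_8$. Therefore
$\frac85<U_0\le\frac85\cdot\frac43\cdot\frac{14}{11}<\frac{14}5$.

Finally, $H:=y^2-1+\frac34U$ satisfies $H'=2y(H-2g)$, so
$Q^2H(r)=4\int_r^\infty gQ|Q'|$. The two monotonicity properties yield
$\frac{12}7g\le H\le2g$, and hence $-\frac13yH\le H'\le0$. The inequality $H\le H(0)$ is
the first part of \eqref{Ubounds}. The lower bound on $H'$ says that $Hf$ is
nondecreasing, so $Hf\ge\kappa-1$. Since $yf=3f'$, this means
$9f'^2\ge(f-1)(f+\kappa)$. Integration gives $f\ge1+(1+\kappa)\sinh^2(r/6)$.
\end{proof}

\begin{prop}[The radial threshold is regular]\label{threshold}
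For each $\omega>0$ there are smooth real radial functions $\phi,\psi$ with
$|\nabla^k\phi|+|\nabla^k\psi|\lsm_k\jb x^{-1-k}$ and
\begin{equation}\label{thr}
\begin{aligned}
\tfrac12\Delta\phi+Q_\omega^{2/3}\big(\tfrac43(1+\phi)+\tfrac13\psi\big)&=0,\\
\big(\tfrac12\Delta-2\omega\big)\psi+Q_\omega^{2/3}\big(\tfrac13(1+\phi)+\tfrac43\psi\big)&=0 .
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
After rescaling, the homogeneous system has the quadratic form
\[
\fq(\phi,\psi):=\int|\nabla\phi|^2+|\nabla\psi|^2+2\psi^2
-\tfrac43U(\phi^2+\psi^2)-\tfrac23U\phi\psi
\]
on the real space $\dot H^1_{\rm rad}\times H^1_{\rm rad}$. We show that $\fq$ is negative
definite on a plane and positive definite on a subspace of codimension at most two. A
nonzero element of the kernel would span, with that plane, a three-dimensional space on
which $\fq\le0$. So the kernel is trivial, and the Fredholm alternative solves
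\eqref{thr}. The pointwise bounds then follow from elliptic regularity and the
exponential decay of $U$.

We use that the operator $-\partial_s(1-s^2)\partial_s$ on odd functions on $(-1,1)$ has
the eigenvalues $2,12,30,\dots$, with the Legendre polynomials $P_1,P_3,P_5,\dots$ as
eigenfunctions.

\emph{The negative plane.} Let $s:=(1-U/U_0)^{1/2}$. Then $s'=a(1-s^2)$ with $a=y/(3s)$,
and $a\le a_0:=(U_0/12)^{1/2}$ by \eqref{Ubounds}. For $u=p(s)$ with
$p\in\operatorname{span}\{P_1,P_3\}$,
\[
\int_0^\infty u'^2dr=\int_0^1a(1-s^2)p'^2ds\le12a_0\int_0^1p^2ds
\le\int_0^1\frac{U_0}ap^2ds=\int_0^\infty Uu^2dr .
\]
Hence $\fq(u/r,0)<0$ whenever $p\ne0$.

\emph{Reduction to a scalar form.} With $\zeta:=\phi+\psi/4$ we have
\[
\fq=\int\Big(|\nabla\phi|^2+\tfrac12|\nabla\psi|^2-\tfrac43U\zeta^2\Big)
+\frac12\int\Big(|\nabla\psi|^2+4\psi^2-\tfrac52U\psi^2\Big).
\]
By Lemma~\ref{ground},
\[
Q^{-5/3}\big(-\Delta+4-\tfrac52U\big)Q^{5/3}=\tfrac73-\tfrac56U-\tfrac{10}9y^2
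\ge\tfrac73-\tfrac56U_0=:c_0>0 .
\]
The ground state substitution therefore bounds the last integral below by
$c_0\|\psi\|_2^2$. Also
$|\nabla\zeta|^2\le\frac98(|\nabla\phi|^2+\frac12|\nabla\psi|^2)$. Thus
\begin{equation}\label{qlow}
\fq\ge\frac89\int\Big(|\nabla\zeta|^2-\tfrac32U\zeta^2\Big)+\frac{c_0}2\|\psi\|_2^2 .
\end{equation}

\emph{The scalar form.} Let $\zeta=u/r$ be smooth with compact support. Put
\[
\theta:=\arctan\big(\sqrt\kappa\tanh(r/6)\big)\in[0,\theta_0),\qquad
\theta_0:=\arctan\sqrt\kappa .
\]
Since $1.2<\kappa<2.1$, we have $\pi/4<\theta_0<1$. Let $\varpi:=d\theta/dr$. Then
\eqref{Ubounds} says $\frac32U\le72\varpi^2$. Moreover $\varpi$ is a constant multiple
of $\sin A\sin B$, where $A:=\theta_0-\theta$ and $B:=\theta_0+\theta$. With
$n:=\sqrt\varpi\,u$, an integration by parts gives
\begin{gather*}
\int_0^\infty\big(u'^2-\tfrac32Uu^2\big)dr\ge\int_0^{\theta_0}\big(n_\theta^2-(Z+72)n^2\big)d\theta,\\
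Z:=\tfrac14(\csc^2A+\csc^2B)+\tfrac12+\tfrac12\cot A\cot B .
\end{gather*}
Set $k:=\pi/(2\theta_0)>\pi/2$. We use three elementary facts. First,
$\csc^2x\le x^{-2}+1$ on $(0,2)$. Second, $\cot A\cot B<1$, because $\cos(A+B)<0$. Third,
$A^{-2}+B^{-2}\le k^2\sec^2k\theta$, by the partial fraction expansion of $\sec^2$.
Together they give $Z\le\frac14k^2\sec^2k\theta+\frac32$. Writing
$n=\sqrt{\cos k\theta}\,p(\sin k\theta)$, we have
\[
\int_0^{\theta_0}\big(n_\theta^2-\tfrac14k^2\sec^2(k\theta)n^2\big)d\theta
=k\int_0^1\big((1-s^2)p'^2+\tfrac14p^2\big)ds,\qquad
\int_0^{\theta_0}n^2d\theta=\frac1k\int_0^1p^2ds .
\]
Let $\ell_i(\zeta):=\int_0^1pP_i\,ds$. Since $30k^2>74$, we conclude that
\[
\int_0^\infty\big(u'^2-\tfrac32Uu^2\big)dr\ge\frac12\int_0^{\theta_0}n^2d\theta
-C\big(\ell_1(\zeta)^2+\ell_3(\zeta)^2\big).
\]
As $\int n^2d\theta=\int\varpi^2u^2dr\lsm\|\nabla\zeta\|_2^2$, both $\ell_i$ and this
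inequality extend to $\dot H^1_{\rm rad}$. By \eqref{qlow}, $\fq$ is positive definite on
$\{\ell_1(\zeta)=\ell_3(\zeta)=0\}$.
\end{proof}

\section{The equation linearized around a soliton}\label{sec-lin}

Fix $\omega>0$, and set
\begin{gather*}
\cL:=-\tfrac12\Delta+\omega-F'(Q_\omega),\qquad\cA:=-i\cL,\\
X_0:=\operatorname{span}_\R\{iQ_\omega,\ \partial_\omega Q_\omega,\ \partial_kQ_\omega,\
ix_kQ_\omega:\ k=1,2,3\}.
\end{gather*}
The group $e^{t\cA}$ preserves $\jb{\cL f,f}$ and the symplectic form $\jb{if,g}$. The
space $X_0$ is invariant, $\cA^2=0$ on it, and the symplectic form is nondegenerate on
it. Let $X^s$ be its symplectic complement in $H^s$, write $X$ for $X^0$, and let $\Pi_0$
be the projection onto $X_0$ along $X$. Since the power is mass subcritical,
Weinstein's theorem \cite{We} gives
\begin{equation}\label{coer}
\jb{\cL f,f}\sim\|f\|_{H^1}^2,\qquad f\in X^1 .
\end{equation}

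\subsection{An invariant inner product}

\begin{lem}\label{number}
There is a compact operator $\cK:X\to L^2$ such that $\fn(f,g):=\jb{(1+\cK)f,g}$ is an
inner product on $X$, equivalent to that of $L^2$, for which $\cA$ is skew-adjoint.
Moreover $\jb{if,g}=-\fn(\cA|\cA|^{-1}f,g)$, where $|\cA|:=(-\cA^2)^{1/2}$.
\end{lem}

\begin{proof}
By \eqref{coer}, $\cA$ is skew-adjoint on $X^1$ for the inner product $\jb{\cL f,g}$. For
real $\tau$, the operator $\tau-\cA:X^{s+2}\to X^s$ is Fredholm of index zero. It is
injective by \eqref{coer} and skew-adjointness, so it is invertible. Define
$\fn(f,g):=\jb{\cL|\cA|^{-1}f,g}$ on $X^1$. This inner product is invariant. Its norm is
the interpolation norm halfway between $\|f\|_{H^1}$ and
$\|\cA^{-1}f\|_{H^1}\sim\|f\|_{H^{-1}}$, so it is equivalent to $\|f\|_2$.

The spectral theorem gives
\[
\cL|\cA|^{-1}f=i\cA|\cA|^{-1}f
=\frac i\pi\int_0^\infty\big((\tau-\cA)^{-1}-(\tau+\cA)^{-1}\big)f\,d\tau .
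\]
For $\cA_\infty:=-i(-\frac12\Delta+\omega)$ the same integral equals $f$. The difference
\[
(\tau\mp\cA)^{-1}-(\tau\mp\cA_\infty)^{-1}
=\pm(\tau\mp\cA_\infty)^{-1}iF'(Q_\omega)(\tau\mp\cA)^{-1}
\]
is compact from $X$ to $L^2$, with norm $O(\jb\tau^{-2})$. Thus $\cK$ is compact. The
last assertion follows from $(\cA|\cA|^{-1})^2=-1$.
\end{proof}

Let $X=X_d\oplus X_c$ be the decomposition into the pure point and continuous subspaces
of $\cA$. Let $\Pi_d,\Pi_c$ be the projections, extended by zero on $X_0$. By
Lemma~\ref{number}, the spaces $X_0,X_d,X_c$ are symplectically orthogonal.

\subsection{Strichartz estimates with a power loss}

The next lemma uses the continuation of the resolvent, as in \cite{Ra}. The loss
corresponds to the $t^{-1/2}$ decay found at a singular threshold in \cite{JK,ES}. Fix
$\rho:=e^{-c|x|}$ with $c>0$ so small that $Q_\omega^{2/3}\lsm\rho^2$.

\begin{lem}[Local decay]\label{local}
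The space $X_d$ is a finite-dimensional subspace of $H^2$. For $T\ge1$,
\[
\|\rho e^{t\cA}\Pi_cf\|_{L^2([-T,T];L^2)}\lsm T^{1/4}\|f\|_2 .
\]
\end{lem}

\begin{proof}
We complexify through $f\mapsto(f,\bar f)$ and denote the Hermitian product of
$L^2(\R^3;\C^2)$ by $(\cdot,\cdot)$. Then $\cA$ becomes $-i\cH$, where
\[
\cH=\cH_0+\rho M\rho,\qquad\cH_0=\sigma_3(-\tfrac12\Delta+\omega),\qquad
\sigma_3=\operatorname{diag}(1,-1),
\]
and $M$ is a bounded matrix function. By Lemma~\ref{number}, $\cH$ is self-adjoint on
$(X,\fn)$. After normalizing $\fn$, we have $(\sigma_3f,g)=\fn(\operatorname{sgn}(\cH)f,g)$
on $X$.

For $\Im z>0$ let $\Gamma_0(z):=\rho(\cH_0-z)^{-1}\rho$. Its entries have the kernels
$\pm\rho(x)\rho(y)e^{ik_\pm|x-y|}/(2\pi|x-y|)$, where $k_\pm^2=2(\pm z-\omega)$. So
$\Gamma_0$ continues to a compact-valued analytic function near each real point. The
local variable is $z$, except at $\pm\omega$, where it is $k_\pm$. Also
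$\|\Gamma_0(z)\|\to0$ as $|\Re z|\to\infty$, uniformly for $0\le\Im z\le1$ \cite{Ag}. By
the analytic Fredholm theorem, $1+\Gamma_0M$ is invertible at all but finitely many real
points, and $\rho(\cH-z)^{-1}\rho=(1+\Gamma_0M)^{-1}\Gamma_0$ is meromorphic in the local
variables.

If $\cH f=\lambda f$ with $f\in H^2$ and $\lambda\in\R$, then
\[
f+(\cH_0-\lambda-i\delta)^{-1}\rho M\rho f=-i\delta(\cH_0-\lambda-i\delta)^{-1}f\to0
\qquad(\delta\downarrow0).
\]
So $\rho f\in\ker(1+\Gamma_0(\lambda)M)$. This proves that $\dim X_d<\infty$.

It follows that $\Gamma(z):=\rho(\cH-z)^{-1}\Pi_c\rho$ is also meromorphic. As $\cH$ has
no eigenvalue on $X_c$, we have $\delta\Gamma(\lambda+i\delta)\to0$ strongly for every
real $\lambda$. Hence $\Gamma$ has no real pole, except possibly a simple pole in $k_\pm$
at $\pm\omega$. Therefore $\|\Gamma(\lambda+i\delta)\|\lsm\delta^{-1/2}$ for
$0<\delta\le1$.

Let $\mathsf E$ be the spectral resolution of $\cH$ on $X_c$, extended by zero on
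$X_0\oplus X_d$. It is supported in $|\mu|\ge\omega$. If $\nu$ is the spectral measure of
$\Pi_c\rho g$, then
\[
\Im(\sigma_3\Gamma(\lambda+i\delta)g,g)
=\int\frac{\delta\operatorname{sgn}\mu}{(\mu-\lambda)^2+\delta^2}\,d\nu(\mu).
\]
The region $\mu\lambda\le0$ contributes $O(\delta\|g\|_2^2)$. So
$\|\mathsf E(J)\rho\|\lsm|J|^{1/4}$ for every interval with $|J|\le1$. Since
$\mathsf E(J)^*=\sigma_3\mathsf E(J)\sigma_3$, the same bound holds for
$\rho\,\mathsf E(J)$.

Partition $\R$ into intervals $J$ of length $1/T$. Take a Schwartz function $\Xi$ with
$\Xi\ge1$ on $[-1,1]$ and $\widehat\Xi$ compactly supported. The functions
$\Xi(t/T)\rho e^{-it\cH}\mathsf E(J)f$ have boundedly overlapping Fourier supports in
$t$. The square of the norm to be estimated is thus at most
$C\sum_JT\cdot T^{-1/2}\|\mathsf E(J)f\|_2^2\lsm T^{1/2}\|f\|_2^2$.
\end{proof}

\begin{prop}\label{strich}
Let $T\ge1$, let $I\ni t_1$ be an interval with $|I|\le T$, and let $f,g\in L^1(I;L^2)$.
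Suppose $\eta\in C(I;X_c)$ solves $\partial_t\eta=\cA\eta+\Pi_c(f+g)$. Then, for
$0<\delta\le1$,
\begin{multline*}
\|\eta\|_{L^\infty L^2}+T^{-1/4}\|\eta\|_{L^2L^6}
+(\delta T)^{-1/2}\|\eta\|_{L^2L^2(|x|\le\delta\sqrt T)}\\
\lsm\|\eta(t_1)\|_2+\|f\|_{L^1L^2}+T^{5/24}\|g\|_{L^{12/7}L^{9/7}} .
\end{multline*}
\end{prop}

\begin{proof}
First let $f=g=0$ and $\|\eta(t_1)\|_2=1$. The $L^\infty L^2$ bound follows from
Lemma~\ref{number}. We view $\eta$ as a solution of the free equation with source
$iF'(Q_\omega)\eta$. The endpoint Strichartz estimate \cite{KT} and Lemma~\ref{local}
give the $L^2L^6$ bound.

On a ball $B_r$, the free wave has $L^2L^2$ norm $O(r)$, by the Strichartz and H\"older
inequalities. Since $\sup_y\int_{B_r}|x-y|^{-2}dx\lsm r$, the operator
$1_{B_r}(-\Delta-z)^{-1}\rho$ has Hilbert--Schmidt norm $O(r^{1/2})$, uniformly for
nonreal $z$. By Plancherel's theorem in time and Lemma~\ref{local}, the Duhamel term has
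norm $O(r^{1/2}T^{1/4})$ in $L^2L^2(B_r)$. Taking $r=\delta\sqrt T$ gives the third
bound.

The source $f$ is handled by Minkowski's inequality. Interpolating the first two bounds,
$e^{t\cA}\Pi_c$ maps $L^2$ to $L^{12/5}L^{9/2}$ with norm $O(T^{5/24})$. Duality with
respect to the symplectic form gives, for each subinterval $I'$,
\[
\Big\|\int_{I'}e^{(t_1-s)\cA}\Pi_cg(s)\,ds\Big\|_2\lsm T^{5/24}\|g\|_{L^{12/7}L^{9/7}} .
\]
This is the $L^\infty L^2$ bound for the source $g$. Since $12/7<2$, the other two follow
from the homogeneous bounds and the Christ--Kiselev lemma \cite{CK}.
\end{proof}

\section{The asymptotic profile}

From now on $W\in H^2$ and the solitons are fixed, and $\eps:=1/100$.

\subsection{A regular radiation profile}

The error of $A_W$ is of order $t^{-2}(\log t)^2$, which is too large for our purpose. We
replace $A_W$ by an almost exact solution with two derivatives.

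\begin{prop}\label{rad}
For large $t$ there is $w=\cP_tb$, with $b\in C_tH^2\cap C^1_tL^2$, such that
\begin{gather}
\|b-V\|_2\lsm t^{-1}(\log t)^2,\qquad\|b-V\|_\infty\lsm t^{-1/5},\qquad
\|b\|_{H^2}\lsm t^\eps,\label{rad1}\\
\|(i\partial_t+\tfrac12\Delta)w+F(w)\|_\Sigma\lsm t^{-3},\qquad
\|D^2w\|_{L^2([T,2T];L^6)}\lsm T^{-2+\eps}.\label{rad2}
\end{gather}
\end{prop}

\begin{proof}
By Lemma~\ref{comp}, a contraction in the $L^2$ metric on a ball of $L^\infty H^2$ solves
\eqref{ray} locally in $C_tH^2$. The solution continues as long as $\|b\|_\infty^{2/3}$
is integrable. For large $S$, let $b_S$ be the solution with $b_S(S)=V(S)$. We claim that
$b_S$ exists and satisfies \eqref{rad1} on $[S^{1/10},S]$, uniformly in $S$.

Let $z:=b_S-V$, and suppose $\|z\|_\infty\le\delta\le1$ on a subinterval ending at $S$.
Then $z$ solves \eqref{linray} with
\[
\|f\|_2\lsm t^{-2}(\log t)^2+\delta^{2/3}t^{-1}\|z\|_2 .
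\]
Also $\|\nabla b_S\|_4^2\lsm\|\nabla V\|_4^2+\delta\|\Delta z\|_2
\lsm(\log t)^2+\delta\|\Delta b_S\|_2$. By Lemma~\ref{comp} and Young's inequality,
$\Delta b_S$ solves \eqref{linray} with
\[
\|f\|_2\le t^{-1}\big(C\delta^{1/6}\|\Delta b_S\|_2+C(\delta)(\log t)^2\big).
\]
Take $\sigma=\eps/40$ in Lemma~\ref{SWlem}, and then fix $\delta$ with
$C_\sigma\delta^{1/6}\ll\sigma$. Gronwall's inequality absorbs the terms containing a
power of $\delta$, at the cost of replacing $\sigma$ by $2\sigma$. We obtain
\[
\|z\|_2\lsm t^{-1}(\log t)^2,\qquad\|b_S\|_{H^2}\lsm S^{\eps/10}\le t^\eps .
\]
Hence $\|z\|_\infty\lsm\|z\|_2^{1/4}\|z\|_{H^2}^{3/4}\lsm t^{-1/5}$, and the claim follows
by continuity.

For $S'=2^8S$, the difference $b_S-b_{S'}$ solves \eqref{linray} with
$|f|\lsm\delta^{2/3}t^{-1}|b_S-b_{S'}|$. At time $S$ its $L^2$ norm is
$O(S^{-1}(\log S)^2)$. So this norm is $O(S^{-3/4})$ on $[(S')^{1/10},S]$.

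Take a smooth partition of unity $\sum_n\varsigma(2^{-n}t)=1$ with $\varsigma$ supported
in $[\frac12,2]$, and set $b:=\sum_n\varsigma(2^{-n}t)b_{2^{8n}}$. Then \eqref{rad1}
holds. At time $t$, the solutions which enter the sum differ by $O(t^{-6})$ in $L^2$. The
error of $b$ in \eqref{ray} is therefore $O(t^{-7})$ in $L^2$. By Lemma~\ref{comp} it is
$O(t^{-1+\eps})$ in $H^2$. Interpolation gives the first part of \eqref{rad2}. Finally,
$t^2D^2w=\cP_t\nabla^2b$ solves the free equation with a source $O(t^{-1+\eps})$ in
$L^2$. The endpoint Strichartz estimate gives the second part.
\end{proof}

In particular, $\|w\|_\infty\lsm t^{-3/2}$ and $\|Dw\|_6+\|D^2w\|_2\lsm t^{-2+\eps}$.

\subsection{The wave scattered by the solitons}

For parameters $\pi_j=(\theta_j,\zeta_j,\nu_j,\mu_j)$, set
\[
R_j:=e^{i\theta_j+i\nu_j\cdot(x-\zeta_j)}Q_{\mu_j}(x-\zeta_j).
\]
The soliton $S_j$ corresponds to
$\pi_j^*(t):=(\gamma_j+(\omega_j+|v_j|^2/2)t,\,x_j+v_jt,\,v_j,\,\omega_j)$. Along a $C^1$
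path $\pi=(\pi_j)_j$ we have
\begin{equation}\label{mod}
(i\partial_t+\tfrac12\Delta)R_j+F(R_j)=i\,m_j\cdot\partial_{\pi_j}R_j,\qquad
m_j:=\big(\dot\theta_j-\mu_j-\tfrac12|\nu_j|^2,\ \dot\zeta_j-\nu_j,\ \dot\nu_j,\ \dot\mu_j\big).
\end{equation}
Put $m:=(m_j)_j$. We call a path on $[T_*,T^*]$ \emph{admissible} if
$\pi(T^*)=\pi^*(T^*)$ and $\int_t^{T^*}|m|\le t^{-6/5}$ for all $t$. In that case
\begin{equation}\label{par}
|\nu_j-v_j|+|\mu_j-\omega_j|\lsm t^{-6/5},\qquad|\pi-\pi^*|\lsm t^{-1/5}.
\end{equation}
Below, $T_*$ is large and all bounds are uniform over admissible paths.

Let $\cL_j,\cA_j,\phi_j,\psi_j$ be the objects of Section~\ref{sec-lin} and
Proposition~\ref{threshold} for $\omega=\omega_j$. The frame of the $j$th soliton is
$\cG_jf(x):=e^{-i\theta_j-iv_j\cdot x}f(x+\zeta_j)$. Direct computation gives
\begin{gather}
\cG_jD=\big(\nabla-it^{-1}(x+\zeta_j-v_jt)\big)\cG_j,\qquad
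|\cG_jR_j-Q_{\omega_j}|\lsm t^{-6/5}Q_{\omega_j}^{3/4},\label{frame1}\\
\begin{aligned}
\cG_j(i\partial_t+\tfrac12\Delta)&=(i\partial_t+\tfrac12\Delta-\omega_j+\cB_j^0)\cG_j,\\
\cG_j(i\partial_t+\tfrac12\Delta+F'(R_j))&=(i\partial_t-\cL_j+\cB_j)\cG_j,
\end{aligned}\label{frame2}
\end{gather}
where
\[
\cB_j^0:=-i(\dot\zeta_j-v_j)\cdot\nabla
-\big(\dot\theta_j-\omega_j-v_j\cdot\dot\zeta_j+\tfrac12|v_j|^2\big),\qquad
\cB_j:=\cB_j^0+F'(\cG_jR_j)-F'(Q_{\omega_j}).
\]
The coefficients of $\cB_j^0$ and $\cB_j$ are $O(|m|+t^{-6/5})$ in $W^{1,\infty}$.

Fix a real $\varphi\in C_c^\infty$ with $\int\varphi=1$. For a function $g(t,x)$, define
\[
q_j:=\int\varphi\,\cG_jg\,dx,\qquad
\cC g:=\sum_j\cG_j^{-1}\big[\chi(x/\sqrt t)(q_j\phi_j+\bar q_j\psi_j)\big],\qquad
\cV:=\sum_jF'(R_j).
\]
Proposition~\ref{threshold} gives
\begin{equation}\label{Cbound}
|D^k\cC g|\lsm\|g\|_\infty\sum_j\jb{x-\zeta_j}^{-1}\quad(k\le2),\qquad
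\|\cC g\|_\Sigma\lsm t^{1/4}\|g\|_\infty .
\end{equation}

\begin{lem}\label{dress}
If $\cP_t^{-1}g\in C_tH^2\cap C^1_tL^2$, then
\begin{multline*}
\big\|(i\partial_t+\tfrac12\Delta)\cC g+\cV(g+\cC g)\big\|_\Sigma\\
\lsm t^{1/4}\Big(\|(i\partial_t+\tfrac12\Delta)g\|_{L^2+L^\infty}+\|D^2g\|_6
+t^{-1/2}\|D^2g\|_2+(t^{-1}+|m|)\|g\|_\infty\Big).
\end{multline*}
\end{lem}

\begin{proof}
Terms involving two different solitons are $O(e^{-ct}\|g\|_\infty)$. So we work in the
$j$th frame and drop the index. Put $\chi_t:=\chi(\cdot/\sqrt t)$,
$c:=q\phi+\bar q\psi$ and $q_1:=i\dot q-\omega q$. By \eqref{frame2} and \eqref{thr}, the
expression to be estimated is
\begin{multline*}
\chi_t(q_1\phi-\bar q_1\psi)+[i\partial_t+\tfrac12\Delta,\chi_t]c+\cB(\chi_tc)\\
+\big(F'(\cG R)-\chi_tF'(Q_\omega)\big)q+F'(\cG R)(\cG g-q).
\end{multline*}
The second, third and fourth terms have norm
$O(t^{1/4}(t^{-1}+|m|)\|g\|_\infty)$. For the fifth, \eqref{frame1} gives
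\[
|\cG g-q|+|\nabla\cG g|\lsm\jb x^2\big(\|Dg\|_\infty+t^{-1}\|g\|_\infty\big),
\]
and $\|Dg\|_\infty\lsm\|Dg\|_6^{1/2}\|D^2g\|_6^{1/2}
\lsm t^{-1/4}\|D^2g\|_2+t^{1/4}\|D^2g\|_6$. The first term has norm
$O(t^{1/4}|q_1|)$. By \eqref{frame2},
\[
q_1=\int\varphi\,\big(\cG(i\partial_t+\tfrac12\Delta)g-\tfrac12\Delta\cG g-\cB^0\cG g\big).
\]
On the support of $\varphi$ we have
$|\Delta\cG g|\lsm|\cG D^2g|+t^{-1}(\|Dg\|_\infty+\|g\|_\infty)$. Moving $\cB^0$ onto
$\varphi$ completes the proof.
\end{proof}

\subsection{Error estimate for the full profile}

Set
\[
\wt w:=w+\cC w,\qquad\Phi:=\sum_jR_j+\wt w,\qquad
\cE:=(i\partial_t+\tfrac12\Delta)\Phi+F(\Phi).
\]
The profile $\Phi$ depends only on $t$ and $\pi(t)$. We have
$\|\wt w\|_\infty+\|D\wt w\|_6\lsm t^{-3/2}$. Let $B_j:=\{|x-\zeta_j|\le(\log t)^2\}$.
Outside $B_j$, the function $R_j$ and its derivatives are smaller than any power of
$1/t$, in every Lebesgue norm.

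\begin{prop}\label{error}
Let $\alpha(t):=t^{-9/4+\eps}+t^{1/4}\|D^2w(t)\|_6$. Then
$\int_T^{2T}\alpha\lsm T^{-5/4+\eps}$, and
\[
\Big\|\cE-i\sum_jm_j\cdot\partial_{\pi_j}R_j\Big\|_\Sigma\lsm\alpha+t^{-5/4}|m| .
\]
\end{prop}

\begin{proof}
The bound on $\alpha$ follows from \eqref{rad2}. By \eqref{mod}, we must estimate
\[
\big[(i\partial_t+\tfrac12\Delta)w+F(w)\big]
+\big[(i\partial_t+\tfrac12\Delta)\cC w+\cV\wt w\big]+\big[F(\wt w)-F(w)\big]+\mathcal I,
\]
where $\mathcal I:=F(\Phi)-\sum_jF(R_j)-\cV\wt w-F(\wt w)$. The first two brackets are
covered by Proposition~\ref{rad} and Lemma~\ref{dress}, since
$\|F(w)\|_\infty\lsm t^{-5/2}$. By \eqref{Cbound}, the third has norm
\[
\lsm t^{-1}\|\cC w\|_\Sigma+\|\cC w\|_2^{2/3}\|Dw\|_6\lsm t^{-9/4}.
\]
Up to terms smaller than any power of $1/t$, $\mathcal I$ vanishes outside the balls and
equals $\cN_{R_j}(\wt w)-F(\wt w)$ on $B_j$. There $|DR_j|\lsm|R_j|$. Treating the cases
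$|k|\le|z|/2$ and $|k|>|z|/2$ separately, we see that
$|F'(z+k)-F'(z)-F''(z)k|\lsm|k|^{5/3}/|z|$. Hence on $B_j$ this function and its
derivative $D$ are $O(|\wt w|^{5/3}+|\wt w|^{2/3}|D\wt w|)$. This gives
$\|\mathcal I\|_\Sigma\lsm t^{-5/2}(\log t)^3$.
\end{proof}

\section{Proof of the main theorem}

\subsection{The backward problem and modulation}

For large $T^*$, let $u$ be the $L^2$ solution which equals $\Phi$ at time $T^*$, with
$\pi=\pi^*(T^*)$. The function $(x+it\nabla)u$ belongs to all Strichartz spaces locally
in time \cite{Ca}, so $u\in L^2_{\rm loc}((0,\infty);L^\infty)$. By Lemma~\ref{comp},
$\cP_t^{-1}u\in C_tH^2\cap C_t^1L^2$ for $t>0$. This justifies the computations below.

Choose smooth nonnegative functions $\chi_0,\dots,\chi_N$ of $x/t$ with
$\sum_j\chi_j^2=1$. For $j\ge1$ we require that the supports be compact and disjoint, and
that $\chi_j=1$ near $x/t=v_j$. Write
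\[
h:=u-\Phi,\qquad h_j:=\cG_j(\chi_jh),\qquad\cG_0:=1,\qquad\cA_0:=\tfrac i2\Delta .
\]
For $j\ge1$, the projections applied to $h_j$ are those of $\cA_j$. The components of
$\cG_j\partial_{\pi_j}R_j$ are close to a fixed basis of $X_0$, and
$\|\partial_\pi\cC w\|_2\lsm t^{-5/4}$. So, as long as $\|h\|_2$ and $|\pi-\pi^*|$ are
small, the implicit function theorem continues $\pi$ backward from $\pi^*(T^*)$ as a $C^1$
path with
\begin{equation}\label{orth}
\Pi_0h_j=0,\qquad j=1,\dots,N .
\end{equation}
We assume that, on an interval $[T_*,T^*]$,
\begin{equation}\label{boot}
\|h(t)\|_\Sigma+\int_t^{T^*}|m|\le t^{-6/5}.
\end{equation}
We shall prove that the left side is in fact $o(t^{-6/5})$. In this section $o(\cdot)$
refers to $t\to\infty$ or $T\to\infty$, and is uniform in $T_*$ and $T^*$.

With $\cU:=F'(\Phi)-\cV$ and $\cN:=\cN_\Phi(h)$, the equation for $h$ is
\begin{equation}\label{heq}
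\partial_th=i\big(\tfrac12\Delta+\cV+\cU\big)h+i\cN+i\cE .
\end{equation}
The map $F'$ is H\"older continuous, and smooth away from zero. So \eqref{rad1} and
\eqref{Cbound} give, for each fixed $r$,
\begin{equation}\label{U}
\|\cU\|_\infty\lsm t^{-1},\qquad\sup_{|x-\zeta_j|\le r}|\cU|=o(t^{-1}),\qquad
\sup_{x\notin\bigcup_jB_j}|\cU-F'(A_W)|=o(t^{-1}).
\end{equation}
By \eqref{frame2}, for $0\le j\le N$,
\begin{gather}
\partial_th_j=\cA_jh_j+f_j+i\cN_j+r_j,\label{hj}\\
f_j:=\cG_j\big([\partial_t-\tfrac i2\Delta,\chi_j]h+i\chi_j\cU h\big),\qquad
\cN_j:=\cG_j(\chi_j\cN),\notag
\end{gather}
where $\|r_j-i\cG_j\chi_j\cE\|_2\lsm(|m|+t^{-6/5})t^{-6/5}$. The commutator is supported
in $|x|\lsm t$, at distance $\gtrsim t$ from the solitons, and its norm is
$O(t^{-1}\|h\|_\Sigma)$. A compact operator $\mathcal T$ satisfies
$\|\mathcal T1_{|x|>r}\|\to0$ as $r\to\infty$. So \eqref{U} gives
\begin{equation}\label{fj}
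\|f_j\|_2\lsm t^{-11/5},\qquad
\|\mathcal Tf_j\|_2=o(t^{-11/5})\quad\text{for $j\ge1$ and each compact $\mathcal T$}.
\end{equation}
Since $\sum_j\chi_j^2=1$, the commutators cancel in the sum
\begin{equation}\label{cancel}
\sum_{j=0}^N\jb{f_j,h_j}=\jb{i\cU h,h}.
\end{equation}

\begin{lem}[Modulation estimate]\label{modlem}
We have $\int_t^{T^*}\big(|m|+\|\cE\|_\Sigma+\sum_j\|r_j\|_2\big)=o(t^{-6/5})$.
\end{lem}

\begin{proof}
We have $|R_j|\le|\Phi|+Ct^{-3/2}$ everywhere. By \eqref{N1},
$|R_j|^{1/3}|\cN|\lsm|h|^2+t^{-1/2}|h|^{5/3}$, and so
\begin{equation}\label{RN}
\int|R_j|^{2/3}|\cN|\lsm\|h\|_2^2+t^{-5/2}.
\end{equation}
Each element of $X_0$ is $O(|\cG_jR_j|^{2/3})$, so $\|\Pi_0i\cN_j\|_2\lsm t^{-12/5}$. By
\eqref{orth} and \eqref{hj}, $\Pi_0(f_j+i\cN_j+r_j)=0$. Proposition~\ref{error} and
\eqref{fj} then give $|m_j|\lsm\alpha+o(t^{-11/5})+o(1)|m|$. We sum in $j$ and integrate,
using $\frac54-\eps>\frac65$.
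\end{proof}

\subsection{The $L^2$ estimate on long time intervals}

\begin{prop}\label{block}
There is a constant $C_*$ with the following property. For each fixed $L\ge2$, if
$I=[T,T_1]\subset[T_*,T^*]$ and $T_1\le LT$, then
\[
\|h(T)\|_2\le C_*L\|h(T_1)\|_2+o(T^{-6/5}).
\]
\end{prop}

We prove three lemmas first. Throughout, $a:=T^{-6/5}$, and spacetime norms are taken
over $I$. Constants depend on $L$, or on the parameters $\delta,K$ below, only where this
is indicated. The terms $o(\cdot)$ are taken with $L,\delta,K$ fixed.

For $j\ge1$ write $h_j=\xi_j+\eta_j$, with $\xi_j:=\Pi_dh_j$ and $\eta_j:=\Pi_ch_j$. By
\eqref{N1} and \eqref{boot}, $\|\cN\|_r\lsm t^{-2}$ for $\frac65\le r\le2$. Hence
\begin{equation}\label{Nsmall}
T^{5/24}\|\cN\|_{L^{12/7}L^{9/7}}+\|\cN\|_{L^2L^{6/5}}\lsm_LT^{-29/24}=o(a).
\end{equation}
Proposition~\ref{strich} and the free Strichartz estimate, applied to \eqref{hj}, give for
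$0<\delta\le1$
\begin{equation}\label{disp}
\|h_0\|_{L^2L^6}\lsm_La,\qquad\|\eta_j\|_{L^2L^6}\lsm_LT^{1/4}a,\qquad
\|\eta_j\|_{L^2L^2(|x|\le\delta\sqrt T)}\lsm_L\sqrt{\delta T}\,a .
\end{equation}

\begin{lem}[The solitons cause no growth]\label{nogrowth}
For $t\in I$,
\[
\|h(t)\|_2^2\lsm\|h(T_1)\|_2^2+\Big|\int_t^{T_1}\jb{i\cU h,h}\,d\tau\Big|+o(a^2).
\]
\end{lem}

\begin{proof}
\emph{Discrete modes.} Fix $j\ge1$, and write $Q:=Q_{\omega_j}$ and
$\Psi:=\cG_j(R_j+\wt w)$. We claim that
\begin{equation}\label{red}
\|\cN_j-\cN_Q(\xi_j)\|_{L^1L^2}=o(a).
\end{equation}
On the support of $\chi_j$ we have $1-\chi_j\le\chi_0$, and the other solitons are
exponentially small. So \eqref{N1}, \eqref{N2} and H\"older's inequality give
\[
\|\cN_j-\cN_\Psi(\xi_j)\|_2\lsm a^{2/3}\big(\|h_0\|_6+\|\eta_j\|_6\big)+e^{-ct}.
\]
By \eqref{disp}, the integral over $I$ is $O_L(T^{3/4}a^{5/3})=o(a)$.

To compare $\cN_\Psi(\xi_j)$ with $\cN_Q(\xi_j)$ we use \eqref{frame1}. Where
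$Q\ge t^{-1/2}$, we have $|\Psi|\ge Q/2$. Since $\|\xi_j\|_\infty\lsm a$, both terms are
there $O(t^{1/6}a|\xi_j|)=o(T^{-1})|\xi_j|$. Where $Q<t^{-1/2}$, we have
$|\Psi-Q|\lsm t^{-3/2}$, so the difference is $O(t^{-1}|\xi_j|)$ by \eqref{N2}. The $L^2$
norm of $\xi_j$ on this set is $o(a)$, because $\dim X_d<\infty$. This proves
\eqref{red}.

Let $Y:=\cL_j\xi_j-\cN_Q(\xi_j)$. By \eqref{hj}, \eqref{fj}, \eqref{red} and
Lemma~\ref{modlem},
\[
\partial_t\xi_j=-\Pi_d(iY)+r,\qquad\|r\|_{L^1L^2}=o(a).
\]
The function $H(\xi):=\jb{\cL_j\xi,\xi}-2\int_0^1\jb{\cN_Q(s\xi),\xi}\,ds$ has gradient
$2Y$ at $\xi_j$. By \eqref{coer}, $H(\xi)\sim\|\xi\|_2^2$ for small $\xi\in X_d$.
Symplectic orthogonality gives $\jb{Y,\Pi_d(iY)}=-\jb{i\Pi_d(iY),\Pi_d(iY)}=0$. Hence
$\frac d{dt}H(\xi_j)=2\jb{Y,r}$. Since $\|Y\|_2\lsm a$, we obtain
\begin{equation}\label{xi}
\|\xi_j(t)\|_2^2\lsm\|h(T_1)\|_2^2+o(a^2).
\end{equation}

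\emph{Continuous modes.} Let $\eta$ solve $\partial_t\eta=\cA_j\eta+\Pi_cf_j$ with
$\eta(T_1)=\eta_j(T_1)$. By Proposition~\ref{strich}, \eqref{Nsmall} and
Lemma~\ref{modlem}, $\|\eta-\eta_j\|_{L^\infty L^2}=o(a)$. The operators
$(1+\cK)\Pi_c-1$ and $\Pi_d^*$ are compact. So Lemma~\ref{number} and \eqref{fj} give
\[
\tfrac d{dt}\fn_j(\eta,\eta)=2\jb{(1+\cK)\Pi_cf_j,\eta}=2\jb{f_j,h_j}+o(a^2/T).
\]
Similarly, $\frac d{dt}\|h_0\|_2^2-2\jb{f_0,h_0}=2\jb{i\cN_0+r_0,h_0}$, where $\cN_0$ is
the term in \eqref{hj}. This is $o(a^2)$ in $L^1(I)$, by \eqref{Nsmall}, \eqref{disp} and
Lemma~\ref{modlem}. Summing with \eqref{cancel}, we find
\[
\Big[\|h_0\|_2^2+\sum_{j\ge1}\fn_j(\eta_j,\eta_j)\Big]_t^{T_1}
=2\int_t^{T_1}\jb{i\cU h,h}\,d\tau+o(a^2).
\]
The lemma follows from this identity, \eqref{xi}, and $\|h\|_2^2=\sum_j\|h_j\|_2^2$.
\end{proof}

We now pass to the ray variable $y=x/t$. For $K\ge1$ and $0<\delta\le1/(3L)$, set
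\[
z:=\cP_t^{-1}h,\qquad\Lambda:=K\sqrt T,\qquad P:=\chi(-i\nabla_y/\Lambda),\qquad
\vartheta(y):=1-\sum_j\chi\big(\sqrt T(y-v_j)/\delta\big).
\]

\begin{lem}[Low-frequency estimate]\label{low}
For $t\in I$, $\|Pz(t)\|_2\lsm(T_1/t)\|h(T_1)\|_2+o(a)$.
\end{lem}

\begin{proof}
Let $\|g_0\|_2=1$ and $g:=\cP_te^{-i\Delta/(2t)}Pg_0$. This is a free wave, and
Bernstein's inequality gives
\[
T^{3/4}\|g\|_\infty+T^{1/2}\|g\|_6+T\|D^2g\|_2+T^{3/2}\|D^2g\|_6\lsm_K1 .
\]
Let $\wt g:=g+\cC g$ and $e_g:=(i\partial_t+\frac12\Delta+\cV)\wt g$. By \eqref{Cbound}
and Lemma~\ref{dress},
\[
\|\cC g\|_2+\|\wt g\|_6\lsm_{L,K}T^{-1/2},\qquad\|e_g\|_{L^1L^2}\lsm_{L,K}T^{-1/4}.
\]
Since $\frac12\Delta+\cV$ is symmetric, \eqref{heq} gives
\[
\tfrac d{dt}\jb{ih,\wt g}=-\jb{\cU h+\cN+\cE,\wt g}-\jb{h,e_g}.
\]
The terms with $\cE$ and $e_g$ are $o(a)$ in $L^1(I)$. So is the term with $\cN$, because
$\|\cN\|_{6/5}\lsm T^{-2}$. We have $\|g\|_{L^2(B_j)}=o(1)$, so \eqref{U} lets us replace
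$\cU$ by $F'(A_W)$. Thus, uniformly in $g_0$,
\[
\big[\jb{ih,g}\big]_t^{T_1}=-\int_t^{T_1}\jb{F'(A_W)h,g}\,d\tau+o(a).
\]
By duality, this says that $\|Pz-\ell\|_{L^\infty L^2}=o(a)$, where
\[
i\partial_t\ell+\tfrac1{2t^2}\Delta\ell+\tfrac1tPF'(V)z=0,\qquad\ell(T_1)=Pz(T_1).
\]
The $C^{0,1/3}$ norm of $F'(V)$ is $O(\log t)$, so
$\|[P,F'(V)]\|\lsm\Lambda^{-1/3}\log t=o(1)$. Therefore $\ell$ solves \eqref{linray} with
$\|f\|_{L^1L^2}=o(a)$. We conclude by Lemma~\ref{SWlem} with $\sigma=1$.
\end{proof}

\begin{lem}[High-frequency estimate]\label{high}
Let $Z:=(1-P)(\vartheta z)$. For $t\in I$,
\[
\Big|\int_t^{T_1}\jb{iF'(V)Z,Z}\,\frac{d\tau}\tau\Big|\le C_{L,\delta}K^{-1}a^2+o(a^2).
\]
\end{lem}

\begin{proof}
We first check that
\begin{equation}\label{cut}
\big(\partial_t-\tfrac i{2t^2}\Delta\big)(\vartheta z)=G_0+\operatorname{div}G_1,\qquad
\|G_0\|_{L^1L^2}+\sqrt T\|G_1\|_{L^1L^2}\lsm_{L,\delta}a .
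\end{equation}
Indeed, $[\Delta,\vartheta]z=2\operatorname{div}(z\nabla\vartheta)-z\Delta\vartheta$, and
$|\nabla^k\vartheta|\lsm_\delta T^{k/2}$. The terms $\cV h$, $\cU h$ and $\cE$ of
\eqref{heq} go into $G_0$, since $\cV$ is negligible on the support of $\vartheta$. The
nonlinear term goes into $\operatorname{div}G_1$, because $L^{6/5}\subset\dot H^{-1}$ and
$\|\cP_t^{-1}\cN\|_{6/5}=t^{-1}\|\cN\|_{6/5}\lsm T^{-3/2}a$.

We have $\jb{iF'(V)Z,Z}=\Re\int\beta Z^2$ with $\beta:=-\frac i3|W|^{-4/3}\bar V^2$. Let
$\wt\beta$ be a mollification of $\beta$ in $y$ at scale $T^{-1/4}$. Then
\[
\|\beta-\wt\beta\|_\infty=o(1),\qquad\|\nabla^k\wt\beta\|_\infty\lsm T^{k/4},\qquad
\|\partial_t(t\wt\beta)\|_\infty\lsm1 .
\]
Put $Y:=\Delta^{-1}Z$ and $G:=(1-P)(G_0+\operatorname{div}G_1)$. Then
$\Lambda^2\|Y\|_2+\Lambda\|\nabla Y\|_2\lsm a$, and
\begin{multline*}
\frac d{dt}\int t\wt\beta ZY=\frac it\int\wt\beta Z^2
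+\frac i{2t}\int Z\big(2\nabla\wt\beta\cdot\nabla Y+Y\Delta\wt\beta\big)\\
+\int\partial_t(t\wt\beta)ZY+t\int\wt\beta\big(GY+Z\Delta^{-1}G\big).
\end{multline*}
We integrate in time. The boundary terms and the third term on the right are
$O_L(K^{-2}a^2)$. The second is $O_L(T^{-1/4}a^2)$. The last integrand is
$O\big(ta(\Lambda^{-2}\|G_0\|_2+\Lambda^{-1}\|G_1\|_2)\big)$, so by \eqref{cut} its
integral is $O_{L,\delta}(K^{-1}a^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{block}]
For large $T$, the function $1-\vartheta(x/t)$ is supported in the balls
$|x-\zeta_j|\le3L\delta\sqrt T$. On the $j$th ball, $\cG_jh=\xi_j+\eta_j$. Let
$\lambda(t):=\sum_j\|\eta_j(t)\|_{L^2(|x|\le3L\delta\sqrt T)}$. By \eqref{disp},
\[
\int_I\lambda(t)\,\frac{dt}t\lsm_L\sqrt\delta\,a .
\]
Since $\dim X_d<\infty$, the function $\xi_j/a$ is approximated in $L^2$, uniformly in
time, by its restriction to a fixed ball. This has two consequences. First,
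$\|\cU\cG_j^{-1}\xi_j\|_2=o(a/T)$ by \eqref{U}. With the last part of \eqref{U}, this
gives
\[
\jb{i\cU h,h}=t^{-1}\jb{iF'(V)\vartheta z,\vartheta z}+O(t^{-1}a\lambda)+o(a^2/T).
\]
Second, $\cP_tP\cP_t^{-1}$ maps $L^1$ to $L^2$ with norm
$O((\Lambda/t)^{3/2})=o(1)$. Hence
\[
\|P(\vartheta z)\|_2\le\|Pz\|_2+\lambda+o(a).
\]
We write $\vartheta z=Z+P(\vartheta z)$ and apply Lemmas~\ref{nogrowth}, \ref{low} and
\ref{high}. With $M:=\sup_I\|h\|_2$, the result is
\[
M^2\le C\|h(T_1)\|_2^2+CL\|h(T_1)\|_2\,M
+\big(C_L\sqrt\delta+C_{L,\delta}K^{-1}+o(1)\big)a^2,
\]
where $C$ is independent of $L,\delta,K$. The last bracket can be made arbitrarily small
by choosing first $\delta$, then $K$, then $T$. This proves the proposition.
\end{proof}

Fix $L$ with $C_*L^{-1/5}\le\frac12$, and take $T_1=\min\{LT,T^*\}$. Since $h(T^*)=0$,
Proposition~\ref{block} gives
$T^{6/5}\|h(T)\|_2\le\frac12T_1^{6/5}\|h(T_1)\|_2+o(1)$. By iteration,
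\begin{equation}\label{L2}
\|h(t)\|_2=o(t^{-6/5}).
\end{equation}

\subsection{The pseudo-conformal energy}

The following functional is a pseudo-conformal version of the localized energy of
\cite{MM,MMT}. Its large error terms all contain a factor $\|h\|_2$, which is now under
control.

\begin{lem}\label{energy}
We have $\|Dh(t)\|_2=o(t^{-6/5})$.
\end{lem}

\begin{proof}
Let $\Omega:=\sum_{j\ge1}\omega_j\chi_j$, and set
\begin{gather*}
G(\Phi,h):=\tfrac34|\Phi+h|^{8/3}-\tfrac34|\Phi|^{8/3}-2\Re\big(F(\Phi)\bar h\big),\\
E:=\tfrac12\|Dh\|_2^2+\int\Omega|h|^2-\int G(\Phi,h).
\end{gather*}
Then $E=\frac12\|Dh\|_2^2+O(\|h\|_2^2+\|h\|_\Sigma^{8/3})$. In the ray variables $\Omega$
does not depend on time, while the first and last terms of $E$ carry the factors $t^{-2}$
and $t^{-1}$. Let $\partial_*:=\cP_t\partial_t\cP_t^{-1}$ and
$Y:=-\frac12D\cdot Dh-F(\Phi+h)+F(\Phi)$. Then $\partial_*h=-iY+i\cE$, and
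\[
E'=-\frac1t\|Dh\|_2^2+\frac1t\int G-2\jb{\cN,\partial_*\Phi}+2\jb{Y+\Omega h,-iY+i\cE}.
\]
The invariance $G(e^{is}\Phi,e^{is}h)=G(\Phi,h)$ yields
$\jb{\Omega h,i(F(\Phi+h)-F(\Phi))}=\jb{\cN,i\Omega\Phi}$. An integration by parts gives
$|\jb{\Omega h,iD\cdot Dh}|\lsm t^{-1}\|h\|_2\|Dh\|_2$. Hence
\begin{equation}\label{Eprime}
\Big|E'+\frac2tE\Big|\lsm t^{-1}\|h\|_2\|h\|_\Sigma+t^{-1}\|h\|_\Sigma^{8/3}
+\|\cE\|_\Sigma\|h\|_\Sigma+\int|\cN|\,|\partial_*\Phi-i\Omega\Phi| .
\end{equation}

Now $\partial_*\Phi-i\Omega\Phi=i(\frac12D\cdot D\Phi+F(\Phi)-\Omega\Phi-\cE)$. By
\eqref{par}, both $\nu_j-x/t$ and $\mu_j-\Omega$ are $O(t^{-1}\jb{x-\zeta_j})$. The
equation for $Q_{\mu_j}$ therefore gives
\[
|\partial_*\Phi-i\Omega\Phi|\lsm t^{-1}\sum_j|R_j|^{2/3}+|\wt w|+|D^2\wt w|+|\cE| .
\]
The first term is handled by \eqref{RN}. For the second, we distinguish whether
$\sum_j|R_j|\le|\wt w|/2$ and find
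\[
|\wt w|\lsm t^{-1}|\Phi|^{1/3}+\min\Big\{t^{-3/2},\sum_j|R_j|\Big\}.
\]
We have $|\Phi|^{1/3}|\cN|\lsm|h|^2$. The minimum and $D^2\wt w$ are
$O(t^{-3/2}\log t)$ in $L^2+L^6$, while $\cN=O(t^{-2})$ in $L^2\cap L^{6/5}$. So the last
integral in \eqref{Eprime} is
$O(t^{-1}\|h\|_2^2+t^{-7/2}\log t+t^{-2}\|\cE\|_2)$.

By \eqref{boot} and \eqref{L2}, we conclude that
$|(t^2E)'|\le o(t^{-7/5})+Ct^{4/5}\|\cE\|_\Sigma$. We integrate from $T^*$, where $E=0$,
and use Lemma~\ref{modlem} on dyadic intervals. This gives $t^2E=o(t^{-2/5})$. With
\eqref{L2}, the lemma follows.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{modlem}, \eqref{L2} and Lemma~\ref{energy}, there is $T_0$, independent of
$T^*$, such that \eqref{boot} on $[T_*,T^*]$ with $T_*\ge T_0$ implies the same bound with
a factor $\frac12$. The left side of \eqref{boot} is continuous and vanishes at $T^*$.
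Hence \eqref{boot} holds on all of $[T_0,T^*]$.

Let $u_n$ be the solution with $T^*=n$. By \eqref{rad1} and interpolation,
$\|w-A_W\|_\Sigma\lsm t^{-1}(\log t)^2$. By \eqref{Cbound} and \eqref{par},
$\|\cC w\|_\Sigma+\|R_j-\cG_j^{-1}Q_{\omega_j}\|_\Sigma\lsm t^{-6/5}$. Moreover
\[
\cG_j^{-1}Q_{\omega_j}=e^{i(\theta_j-\theta_j^*)}S_j\big(t,\cdot-(\zeta_j-\zeta_j^*)\big).
\]
So $u_n$ satisfies \eqref{rate2} on $[T_0,n]$, with shifts $O(t^{-1/5})$ and with
constants independent of $n$.

On each compact subinterval of $[T_0,\infty)$, the functions $\cP_t^{-1}u_n$ are bounded
in $L^\infty H^1\cap W^{1,\infty}H^{-1}$. A subsequence converges in $C_tL^2_{\rm loc}$,
and weakly in $H^1$ for every $t$. The corresponding limit $u$ solves \eqref{nls} and
belongs to $L^\infty_{\rm loc}(L^2\cap L^6)$. Then $F(u)\in L^\infty_{\rm loc}L^2$, so $u$
is an $L^2$ solution, and it extends to all times by \cite{Ts}.

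For each $t\ge T_0$, choose a further subsequence along which the shifts converge. Weak
lower semicontinuity of the norm gives \eqref{rate2} for $u$. Since the shifts are
$O(t^{-1/5})$, estimate \eqref{rate1} follows.
\end{proof}

\end{document}
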